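# An explicit equation for the monochromatic three-arm exponent of planar percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the exponent governing three disjoint arms of the same colour in critical planar percolation is given by the unique root of an explicit scalar equation. The equation is a period relation on an elliptic curve. Cutting a Liouville quantum gravity surface along percolation clusters yields a difference equation for boundary lengths, which we solve by Floquet theory.

## 1. Introduction

Consider critical site percolation on the triangular lattice, with colours blue and yellow. The probability that $k$ disjoint blue paths join a neighbourhood of the origin to distance $n$ is $n^{-\xi_k+o(1)}$. The best previous results are as follows.

- Lawler, Schramm and Werner [LSW1] proved $\xi_1=5/48$. When both colours occur among the $k$ arms, the exponent is $(k^2-1)/12$ [SW].
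- Beffara and Nolin [BN] proved that $\xi_k$ exists and lies strictly between consecutive polychromatic exponents. In particular $2/3<\xi_3<5/4$.
- The backbone exponent $\xi_2$ was described as an eigenvalue in [LSW1]. Nolin, Qian, Sun and Zhuang [NQSZ] found an explicit equation for it.
- Jacobsen and Zinn-Justin [JZ] estimated $\xi_3=0.77\pm0.02$. Recently Cai [C] characterised $\xi_3$ as the spectral threshold of an explicit family of positive integral operators, and obtained $\xi_3=0.76928375\ldots$.

To my knowledge, no explicit equation for $\xi_3$, comparable to that of [NQSZ] for $\xi_2$, was known. We prove one.

For $\omega\in(0,\pi/3)$ put
$$c=\cos\omega,\qquad r=\sqrt{27c/2},\qquad D=r^2-\cos3\omega,\qquad R=\sqrt{D+\cosh v},$$
$$J(\psi)=\int_0^\psi\frac{dt}{\sqrt{D+\cos t}},\qquad
I=\frac1{2\pi}\int_0^\infty\log\frac{(R+r)^2+8(\cosh\frac v3-c)^3}{(R-r)^2+8(\cosh\frac v3-c)^3}\,\frac{dv}{R}.$$

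**Theorem.** *The equation*
$$I+2J(3\omega)=J\big(3\arccos(1-\cos\omega)\big)\tag{1}$$
*has exactly one solution $\omega_*\in(0,\pi/3)$, and*
$$\boxed{\;\xi_3=\frac34\Big(1+\frac{\omega_*}{\pi}\Big)^2-\frac1{12}.\;}$$

Numerical quadrature gives $\omega_*\approx0.2080$ and $\xi_3\approx0.7693$, in agreement with [C]. These approximations are not used in the proof. The exponents $\xi_k$ with $k\ge4$ are not treated.

**Method and credit.** Kavvadias and Miller [KM] draw a self-touching SLE on an independent Liouville quantum gravity (LQG) surface. In their exactly solvable case, the pockets it cuts out are quantum disks whose boundary length is split uniformly by two marked points. The geometry becomes an explicit scale-invariant jump law for a pair of lengths, and the KPZ relation converts length exponents into Euclidean ones. We also work on an LQG surface, and obtain a similar structure for the pockets of percolation clusters, using the finite-volume welding theorems of [AHS1].

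Sections 2 and 3 derive a linear equation for a two-point boundary observable. Priority for studying $\xi_3$ through such an observable belongs to [C], although we use no result of that paper. The main new step is the exact solution in Sections 4 and 5. Extracting a spectral condition from the Floquet curve of a periodic difference equation is in the spirit of Kashaev and Sergeev [KS].

Throughout, $\xi=\xi_3$, and $C$ denotes constants that may change from line to line.

## 2. A linear equation from percolation

We use the following standard inputs.

- The RSW, FKG and BK inequalities, arm separation and quasi-multiplicativity [N].
- The polychromatic exponents above, and the half-plane three-arm exponent $2$.
- Cardy's formula [S]: a boundary arc of length $\theta$ has a macroscopic blue arm with probability $\asymp\theta^{1/3}$.
- In Jordan domains, the interfaces and the Jordan domains they cut out converge to a conformally invariant limit [CN].

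Let $U$ be a Jordan domain whose boundary is divided into two arcs, and let $B\subset U$ be a closed Jordan domain. Let $E(U,B)$ be the event that three disjoint blue paths join $B$ to $\partial U$, with at least one ending on each arc.

Equivalently, three disjoint arms exist and each arc is joined to $B$ by some blue path. Indeed, if all three arms end on one arc, follow a blue path from the other arc until it first meets them or $B$, and reroute.

The probability of $E(U,B)$ has a conformally invariant scaling limit $p(U,B)$, for the usual reason. By Menger's theorem, three arms fail to exist exactly when some circuit around $B$ has at most two blue sites. Suppose the boundaries are smooth and some circuit is yellow outside two balls of radius $\delta$. If three arms nevertheless exist, two of them cross the same ball. This produces six arms in the bulk or three at the boundary, which has probability $o(1)$ as $\delta\to0$. So the event can be read from the scaling limit. General Jordan domains are handled by smooth approximation from inside and outside, using arm separation. Separation also lets us assume that arms end at distinct points, away from the marked points.

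Let $B_\varepsilon$ be the closed disc of radius $\varepsilon$ about $0$. Write $p_\varepsilon(\theta)=p(\mathbb D,B_\varepsilon)$ when the marked points $w_1,w_2$ divide the circle into arcs of lengths $\theta$ and $2\pi-\theta$. Let $p_\varepsilon$ be the three-arm probability with no condition on the arcs. Put $\|\theta\|=\min(\theta,2\pi-\theta)$. For $\varepsilon\le1/4$,
$$p_\varepsilon(\theta)\asymp\|\theta\|^{1/3}p_\varepsilon,\qquad \varepsilon^{\xi}\le p_\varepsilon=\varepsilon^{\xi+o(1)}.\tag2$$
The upper bound in the first relation uses independence inside and outside $B_{1/2}$. The lower bound uses FKG and a blue circuit joined to both arcs. The inequality $p_\varepsilon\ge\varepsilon^\xi$ follows from $p_{\varepsilon^n}\le p_\varepsilon^n$.

### Pockets

Take a yellow cluster touching $\partial\mathbb D$, and delete it together with its neighbouring sites, which are blue. A remaining component that abuts $\partial\mathbb D$ is a *pocket*. Its boundary consists of a blue crosscut, the *front*, and an arc of $\partial\mathbb D$, the *base*. The rest of $\partial\mathbb D$ is the *gap*.

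Whether a given set is a pocket depends only on its front and the sites beyond the front. The percolation inside a pocket is therefore unconditioned. Let $\mu$ be the intensity measure of pockets in the scaling limit. By RSW and BK, the number of pockets whose front has endpoints at distance at least $\delta$ has finite moments, and $\mu\neq0$.

**Lemma 1.** *Under $\mu$, the endpoints of the front have intensity $C|x-y|^{-2}dx\,dy$. Given the endpoints, the front is $\mathrm{SLE}_{8/3}(2/3)$, with its force point on the gap side.*

*Proof.* Möbius invariance gives the endpoint intensity. Remove a hull attached to the interior of the base, and let $f$ map the remaining domain conformally onto $\mathbb D$. The intensity of fronts avoiding the hull is the same in both domains. By conformal invariance, the conditional probability of avoiding the hull is
$$|f'(x)f'(y)|\,\frac{|x-y|^2}{|f(x)-f(y)|^2}.$$
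This is one-sided restriction with exponent $1$. By [LSW2, §8], the one-sided restriction measure with exponent $(\rho+2)(3\rho+10)/32$ is unique and is bounded by $\mathrm{SLE}_{8/3}(\rho)$. Take $\rho=2/3$. ∎

For a pocket $U\ni0$, let $\mathrm{CR}(U)$ be its conformal radius at $0$. Let $\theta_U$ be $2\pi$ times the harmonic measure of its front. Let $\mathcal P_\theta$ be the set of pockets containing $0$ with $w_1$ in the gap and $w_2$ in the base. Define
$$K_\eta f(\theta)=\int_{\mathcal P_\theta}\mathrm{CR}(U)^{-\eta}f(\theta_U)\,\mu(dU).$$

**Proposition 2.** *There is a function $\varphi(\theta)=\varphi(2\pi-\theta)\asymp\|\theta\|^{1/3}$ with $K_\xi\varphi=\varphi$.*

*Proof.* **Decomposition.** Work first on the lattice. Let $\mathcal C$ consist of $B_\varepsilon$ and the blue sites connected to it. On $E(\mathbb D,B_\varepsilon)$, the component of $\partial\mathbb D\setminus\mathcal C$ containing $w_1$ does not contain $w_2$. Its ends are joined by a yellow path adjacent to $\mathcal C$. Let $Y$ be the cluster of that path, and suppose it stays away from $B_\varepsilon$.

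We claim that some blue arm avoids the neighbours of $Y$. Otherwise, by duality, there is a circuit around $B_\varepsilon$ made of yellow sites and neighbours of $Y$. Split it at the neighbours of $Y$ and close each piece through $Y$. Winding numbers add, so one of the resulting closed paths, or a closed path within $Y$, surrounds $B_\varepsilon$. It has at most two blue sites, which contradicts the existence of three arms.

Thus $B_\varepsilon$ lies in a pocket $U\in\mathcal P_\theta$ of $Y$, and $E(U,B_\varepsilon)$ occurs.

Conversely, suppose $E(U,B_\varepsilon)$ occurs for a pocket $U\in\mathcal P_\theta$. One or two arms end on its front. Continuing them along the front to its ends gives three arms in $\mathbb D$. Moreover $\mathcal C$ contains the front, so it touches both arcs. The gap of $U$ is then the component of $\partial\mathbb D\setminus\mathcal C$ containing $w_1$, so $U$ is unique.

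Let $\pi_4(\varepsilon)=\varepsilon^{5/4+o(1)}$ be the probability of three blue arms and one yellow arm, with $\pi_4=1$ for $\varepsilon\ge1$. Fix a large constant $L$. In the scaling limit we obtain, for almost every $\varepsilon$,
$$p_\varepsilon(\theta)=\int_{\mathcal P_\theta}\mathbf 1_{\mathrm{CR}(U)\ge L\varepsilon}\,p(U,B_\varepsilon)\,\mu(dU)+O(\pi_4(L\varepsilon)).\tag3$$
To justify the limit, discard pockets whose gap or base is shorter than $\delta$. Their total contribution is at most the probability of a blue arm from within $\delta$ of $w_1$ or $w_2$. The number of remaining pockets is uniformly integrable.

Pockets with $L\varepsilon\le \mathrm{CR}(U)\le2L\varepsilon$ contribute at most $\pi_4(2L\varepsilon)$ to (3). For them, $p(U,B_\varepsilon)\asymp\|\theta_U\|^{1/3}$. Summing over dyadic $\varepsilon$ and using $\xi<5/4$ gives
$$\sup_\theta K_\xi\big(\|\cdot\|^{1/3}\big)(\theta)<\infty.\tag4$$

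**Passage to an eigenfunction.** For $0<\eta<\xi$ put
$$\varphi_\eta(\theta)=\int_0^{1/4}\varepsilon^{-\eta-1}p_\varepsilon(\theta)\,d\varepsilon,\qquad N_\eta=\int_0^{1/4}\varepsilon^{-\eta-1}p_\varepsilon\,d\varepsilon.$$
By (2), $\varphi_\eta\asymp N_\eta\|\theta\|^{1/3}$, and $N_\eta\to\infty$ as $\eta\uparrow\xi$.

Set $e=\varepsilon/\mathrm{CR}(U)\le1/L$. By Koebe distortion, the uniformising map of $U$ sends $B_\varepsilon$ to a set between the discs of radii $e(1\pm Ce)$. Monotonicity in $B$, a change of variable and (2) give
$$\int_0^{\mathrm{CR}(U)/L}\varepsilon^{-\eta-1}p(U,B_\varepsilon)\,d\varepsilon=\mathrm{CR}(U)^{-\eta}\big(\varphi_\eta(\theta_U)+O(\|\theta_U\|^{1/3})\big).$$
Hence (3) and (4) imply $\varphi_\eta=K_\eta\varphi_\eta+O(1)$, uniformly in $\theta$ and $\eta$.

The rotations that put a pocket with gap length $g$ into $\mathcal P_\theta$ have measure $\min(\|\theta\|,\|g\|)$. So $K_\eta\varphi_\eta$ is concave in $\theta$. It follows that $\varphi_\eta/N_\eta$ converges pointwise along a subsequence $\eta\uparrow\xi$. By (4) and dominated convergence, the limit satisfies $K_\xi\varphi=\varphi$. ∎

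## 3. The equation in quantum lengths

Put
$$\gamma=\sqrt{8/3},\qquad Q=\frac\gamma2+\frac2\gamma,\qquad q=\frac12\sqrt{12\xi+1}\in\Big(\frac32,2\Big),\qquad\alpha=Q-\frac{\gamma q}2.$$
Then $\alpha(Q-\alpha/2)=2-\xi$, which is the KPZ relation.

Let $\mathrm{LF}^\alpha$ be the law of $\mathfrak h_0-\alpha\log|z|+\mathbf c$ on $\mathbb D$. Here $\mathfrak h_0$ is a free-boundary Gaussian free field with mean zero on the circle, and $\mathbf c$ has the infinite law $e^{(\alpha-Q)\mathbf c}d\mathbf c$. Let $\mathcal M(W)$ be the measure on two-pointed quantum disks of weight $W$. We use three published facts, each valid up to a multiplicative constant.

**(Q1)** Cutting $\mathcal M(W_1+W_2)$ by an independent $\mathrm{SLE}_{\gamma^2}(W_1-2;W_2-2)$ gives $\int_0^\infty\mathcal M(W_1;\cdot,\ell)\times\mathcal M(W_2;\ell,\cdot)\,d\ell$, where $\ell$ is the interface length [AHS1, Theorem 2.2].

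**(Q2)** The two boundary lengths under $\mathcal M(\gamma^2/2)$ have density $(ab)^{1/2}(a^{3/2}+b^{3/2})^{-2}$ [AHS1, §7].

**(Q3)** Add a point sampled from quantum area to $\mathcal M(W)$, and embed the surface in $\mathbb D$ with that point at $0$ and a uniform rotation. For $W=2$ one gets $\mathrm{LF}^\gamma$, with both boundary points sampled from quantum length. For $W=2+\gamma^2$ one gets $\mathrm{LF}^\gamma$, with boundary points of intensity $|x-y|^{-2}dx\,dy$, independent of the field.

Fact (Q3) consists of the cases $\beta=\gamma$ and $\beta=0$ of the Liouville description of $\mathcal M(W)$, where $\beta=\gamma+(2-W)/\gamma$; see [AHS2, Theorem 2.13] and [ARS, §3]. When $\beta=0$, the added point in $(\mathbb H,0,\infty)$ is distributed by hyperbolic area. Modulo dilations this is $d\vartheta/\sin^2\vartheta$, which equals $|x-y|^{-2}dx\,dy$ modulo rotations.

Write $\langle s\rangle=\sin(2\pi s/3)$, and let $M(a,b)$ be the length density of $\mathcal M(\gamma^2)$. A beta integral shows that the kernel in (Q2) sends $b^s$ to $Cs\,a^{s-1}/\langle s\rangle$. By (Q1), $M$ is that kernel composed with itself. Thus
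$$\int_0^\infty M(a,b)\,b^s\,db=C\,\frac{s(s-1)}{\langle s\rangle\langle s-1\rangle}\,a^{s-2},\qquad-\tfrac12<\operatorname{Re}s<\tfrac32.\tag5$$

Sample a field from $\mathrm{LF}^\alpha$, sample $w_1,w_2$ from its unnormalised length measure, and weight by $\varphi(\theta)$. Let $\Phi(a,b)$ be the resulting density of the quantum lengths of the two arcs. It is symmetric and homogeneous of degree $-q$. Lemma 4 will show that it is finite almost everywhere.

**Lemma 3.** *Let $\Psi(g,b)=\int_0^\infty M(g,\ell)\Phi(\ell,b)\,d\ell$. Then*
$$\Phi(a,b)=C\int_0^{a+b}\min(a,b,g,a+b-g)\,\Psi(g,a+b-g)\,dg.\tag6$$

*Proof.* Consider $\mathrm{LF}^\gamma\otimes\mu$ restricted to $\{0\in U\}$. By Lemma 1, (Q3) and (Q1), the front cuts the surface into two pieces. The pocket is a weight-$2$ disk with an area-typical point, and the other piece has weight $\gamma^2$.

Uniformise $(U,0)$ to $(\mathbb D,0)$. Weight both descriptions by $e^{(\alpha-\gamma)H}$, where $H$ is the average of the transformed field on $\partial B_{1/2}$. This reweighting device is from [ARS]. In the pocket's coordinates, Girsanov's theorem changes $\mathrm{LF}^\gamma$ into $C\,\mathrm{LF}^\alpha$ outside $B_{1/2}$.

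In the original coordinates, $H$ is $Q\log \mathrm{CR}(U)$ plus the average of the field against harmonic measure on a curve around $0$. Outside that curve, this measure has potential $-\log|z|$. Its energy is $\log(2/\mathrm{CR}(U))$. So Girsanov's theorem again gives $\mathrm{LF}^\alpha$ outside the curve, now with the factor
$$C\,\mathrm{CR}(U)^{(\alpha-\gamma)Q-(\alpha^2-\gamma^2)/2}=C\,\mathrm{CR}(U)^{-\xi}.$$
All the lengths involved depend only on the field outside the curve. Therefore, under $\mathrm{CR}(U)^{-\xi}\varphi(\theta_U)\,\mathrm{LF}^\alpha\otimes\mu$, the lengths $(g,g')$ of the gap and the base have density $C\Psi(g,g')$.

Now sample $w_1$ in the gap and $w_2$ in the base from quantum length. The length $a$ of the arc from $w_1$ to $w_2$ has density
$$(\mathbf 1_{[0,g]}*\mathbf 1_{[0,g']})(a)=\min(a,g,g',g+g'-a).$$
Integrating over $U$ first instead produces the weight $K_\xi\varphi=\varphi$. Tonelli's theorem gives (6). ∎

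Define $\hat\Phi(s)=\int_0^\infty\Phi(a,1)a^{-s-1}da$. By symmetry, $\hat\Phi(s)=\hat\Phi(-q-s)$.

**Lemma 4.** *As $s\uparrow\frac12$, we have $\hat\Phi(s)\le C/(\frac12-s)$ and $\hat\Phi(s)\to\infty$.*

*Proof.* Let $X$ be the Gaussian field on the circle with covariance $-\frac43\log|x-y|$, and let $\nu$ be its multiplicative chaos. Integrating out $\mathbf c$ gives
$$\hat\Phi(s)=C\,\mathbb E\iint\varphi(\theta)\,\nu_1^{-1-s}\nu_2^{m}\,\nu(dw_1)\nu(dw_2),\qquad m=q-1+s,$$
where $\nu_1,\nu_2$ are the masses of the two arcs. Recall from [RV] that for an arc $T$ and $0<m<3/2$,
$$\mathbb E\,\nu(T)^m\le C|T|^{\zeta(m)},\qquad\zeta(m)=m+\tfrac23m(1-m).$$

Use a Whitney decomposition of $\{w_1\ne w_2\}$. At each dyadic scale $\delta$ it has $O(1/\delta)$ boxes $T_1\times T_2$. The arcs have length $\delta$, are at distance $\asymp\delta$, and have disjoint triples $3T_1$, $3T_2$.

*Upper bound.* Put $a=1-s$. Integrating in length coordinates gives
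$$\int_{T_1}\int_{T_2}\nu_1^{-1-s}\,d\nu\,d\nu\le C\min(\nu(T_1),\nu(T_2))^a.$$
Also $\nu_2\le\nu((3T_1)^c)+\nu((3T_2)^c)$. We claim that, uniformly for $s$ near $1/2$,
$$\mathbb E\big[\nu(T)^a\,\nu((3T)^c)^m\big]\le C\delta^{\zeta(a)}\qquad(|T|=\delta).\tag7$$

Let $X_T$ be the average of $X$ on $T$, and let $Z=\delta\exp(X_T-\frac12\operatorname{Var}X_T)$. Then $\nu(T)^a\le Z^a+\nu(T)Z^{a-1}$, and both terms have expectation $\asymp\delta^{\zeta(a)}$. By Girsanov's theorem, weighting by either term multiplies $\nu$ outside $3T$ by at most $C|w-x_T|^{-4a/3}$, where $x_T$ is the centre of $T$.

Summing over dyadic distances from $x_T$, the weighted mass has a bounded $m$th moment if $m<3/2$ and $\zeta(m)>4am/3$. At $s=1/2$, both conditions say $q<2$. This proves (7). Consequently
$$\hat\Phi(s)\le C\sum_\delta\delta^{1/3-1+\zeta(1-s)}=C\sum_\delta\delta^{(1-2s)(1+s)/3}\le\frac C{1/2-s}.$$

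*Divergence.* Take $s=1/2$ and a box for which the first arc is the short one. That arc lies in a fixed arc $T\supset T_1\cup T_2$ of length $C\delta$. The second arc contains a fixed distant arc $T'$ of unit length. Define $Z$ from $T_1$ and weight by $Z^{1/2}$.

Under this weighting, the variables $\nu(T_1)/Z$, $\nu(T_2)/Z$, $\nu(T)/Z$ and $\nu(T')$ are tight in $(0,\infty)$, uniformly in $\delta$. Indeed, the rescaled field $X-X_{T_1}$ on $T$ has covariance $-\frac43\log|x-y|+O(1)$, and all the relevant Girsanov shifts are bounded. Kahane's inequality then bounds their moments of orders $\pm1$.

The box therefore contributes at least a constant times $\delta^{1/3}\mathbb EZ^{1/2}\asymp\delta$. Each small scale contributes a positive constant, so $\hat\Phi(1/2)=\infty$. Fatou's lemma completes the proof. ∎

By symmetry and convexity, $\hat\Phi$ is analytic for $-q-\frac12<\operatorname{Re}s<\frac12$, and bounded on closed substrips.

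Put $t=-q-s$. Differentiating (6) at fixed $a+b$ gives, in the sense of distributions,
$$(\partial_a-\partial_b)^2\Phi+C\big(\Psi(a,b)+\Psi(b,a)\big)=0.$$
Take Mellin transforms and use (5). For $\operatorname{Re}s,\operatorname{Re}t<-1/2$,
$$s(s+1)V(s)\hat\Phi(s+1)+t(t+1)V(t)\hat\Phi(s-1)=2st\,\hat\Phi(s),\tag8$$
where $V(s)=1+C_0/(\langle s\rangle\langle s+1\rangle)$ for some constant $C_0$.

Let $s\uparrow-1/2$. Then $\hat\Phi(s+1)\to\infty$, while the other two terms stay bounded. Hence $V(-1/2)=0$, which gives $C_0=3/4$ and
$$V(s)=\frac{\langle s-1\rangle^2}{\langle s\rangle\langle s+1\rangle}.$$
Equation (8) continues $\hat\Phi$ meromorphically to $\mathbb C$, with only real poles. By Lemma 4, the pole at $1/2$ is **simple**, although $V$ has a double zero at $-1/2$. This is the condition that determines $q$.

## 4. Solution of the difference equation

Write
$$q=\tfrac32+2d,\qquad d\in(0,\tfrac14),\qquad\omega=\tfrac{4\pi}3d.$$
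Then $\xi=\frac34(1+\omega/\pi)^2-\frac1{12}$. Define $c,r,D$ from this $\omega$ as in Section 1. Below $y=\operatorname{Im}z$, and estimates as $y\to\pm\infty$ are uniform in vertical strips.

### 4.1. Normal form

Use subscripts for shifts, so that $f_j=f(z+j)$. Put
$$\tau(z)=\cos\tfrac{4\pi z}3-c,\qquad\Pi=\tau_0\tau_1\tau_2=\tfrac14(\cos4\pi z-\cos3\omega),\qquad u=\frac{2\tau_0^2}{\tau_1\tau_2}.$$
The zeros of $\Pi$ are simple and form the set $\Sigma=\pm d+\frac12\mathbb Z$.

**Lemma 5.** *There is a nonzero odd meromorphic function $h$, real on $\mathbb R$, such that:*

1. $h_1+h_{-1}=u\,h_0$;
2. *its poles lie in $\Sigma$, and it is regular at $d-\frac12$, $d+\frac12$, $d+1$ and $d+2$;*
3. $h=\pm h_\infty+o(e^{-\pi|y|})$ *as $y\to\pm\infty$, for some constant $h_\infty$.*

*Proof.* Let $G(z)=\Gamma(1+s)\Gamma(1+t)\hat\Phi(s)$, with $s=z-q/2$. This function is even. In $|\operatorname{Re}z|\le\frac54+d$ its only possible poles are simple ones at
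$$\pm(\tfrac14-d),\qquad\pm(\tfrac54-d),\qquad\pm(\tfrac54+d).$$
By (8), the operator
$$\mathcal Lf(z)=V(z-d)f(z+1)+V(-z-d)f(z-1)-2f(z)$$
annihilates $G(z+\frac34)$. Stirling's formula and this recurrence give $G=O(|y|^{1-q}e^{-\pi|y|})$.

For $|\operatorname{Re}z|<3/4$ define
$$F(z)=C\int_{i\mathbb R}G(w)\tan\tfrac{2\pi(z-w)}3\,dw.$$
For a suitable imaginary constant $C$, Plemelj's formula continues $F$ meromorphically with
$$F(z+\tfrac34)-F(z-\tfrac34)=G(z).$$
The function $F$ is odd and real, and has asymptotics of the form in item 3. In $|\operatorname{Re}z|\le2+d$ it has at most simple poles, at $\pm(1-d)$, $\pm(2-d)$ and $\pm(2+d)$. Define also the odd, $\frac32$-periodic function
$$F^\circ(z)=\cot\tfrac{2\pi(z-d+1)}3+\cot\tfrac{2\pi(z+d-1)}3.$$

Let $f$ be a real linear combination of $F$ and $F^\circ$. Since $V$ has period $\frac32$, the function $\mathcal Lf$ is odd and $\frac32$-periodic, and it tends to $0$ at $\pm i\infty$. In $|\operatorname{Re}z|\le\frac34$ it has at most simple poles at $\pm d$ and $\pm(d+\frac12)$. The possible poles at $\pm(d-\frac12)$ cancel because $V(-\frac12)=0$.

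Residues at opposite points are equal, and the four residues sum to zero. The functions $F$ and $F^\circ$ are linearly independent because $G\not\equiv0$. We can therefore choose $f\not\equiv0$ so that the residue at $d$ vanishes. Then all four residues vanish, and Liouville's theorem gives $\mathcal Lf=0$.

Finally set
$$h(z)=f(z)\,\frac{\langle z-d+1\rangle\langle-z-d+1\rangle}{\langle z-d\rangle\langle-z-d\rangle}.$$
Since $2\langle z-d\rangle\langle-z-d\rangle=\tau(z)$, substitution gives item 1. The numerator cancels the possible simple poles at $d+\frac12$ and $d+2$, which gives item 2. The multiplier is $1+O(e^{-4\pi|y|/3})$, which gives item 3. ∎

### 4.2. The Casoratian

The coefficient $u$ has period $3$, and $u_0u_1u_2=8$. We also have $\tau_0^3+\tau_1^3+\tau_2^3=3\Pi-27c/4$. So the three-step transfer matrix has trace
$$\Delta=8-u_0-u_1-u_2=2+\frac{r^2}{\Pi}.$$
Every solution of the recurrence satisfies
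$$h_3+h_{-3}=\Delta h_0,\qquad h_3=-Ah_1-u_2h_0,\tag9$$
where
$$A=1-u_1u_2=\frac{3\big(1-(\cos\frac{4\pi z}3+c)^2\big)}{\tau_0^2}.$$
The Casoratian (discrete Wronskian) of the two solutions $h(z)$ and $h(z+3)$ is $1$-periodic. It equals
$$\mathcal W=h_3h_{-1}-h_2h_0=Ah_1^2+(\Delta+2u_2)h_0h_1+(1-u_0u_2)h_0^2.\tag{10}$$

**Lemma 6.** *The product $\Pi\,\mathcal W$ is constant.*

*Proof.* The points $d-\frac12$, $d+1$, $-d-\frac12$ and $-d-2$ represent $\Sigma$ modulo $1$. At each of them, $h_0$ and $h_1$ are regular, $u_0$ and $u_1$ have simple poles, and $u_2$ has a double zero. By (10), $\mathcal W$ has at most a simple pole there. So $\Pi\mathcal W$ is entire and $1$-periodic.

By item 3 of Lemma 5,
$$\mathcal W=\pm h_\infty(h_3+h_{-1}-h_2-h_0)+o(e^{-2\pi|y|}).$$
The bracket equals $\sum_{j=0}^2(u_j-2)h_j$. Each $u_j-2$ is $O(e^{-4\pi|y|/3})$, and their sum is $2-\Delta=O(e^{-4\pi|y|})$. So the bracket is also $o(e^{-2\pi|y|})$. Hence $\Pi\mathcal W=o(e^{2\pi|y|})$, and its Fourier series is constant. ∎

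### 4.3. Floquet components

Let $R(z)=\sqrt{D+\cos4\pi z}$, with $\operatorname{Re}R>0$. It is defined off the vertical rays on which $\cos4\pi z\le-D$. Since $R^2=4\Pi+r^2$, the Floquet multipliers are $\lambda^{\pm1}$, where
$$\lambda=\frac{R+r}{R-r},\qquad|\lambda|>1.$$
Put
$$S=\lambda-\lambda^{-1}=\frac{rR}{\Pi},\qquad h^\pm=Sh_0\pm(h_3-h_{-3}),\qquad\rho=\frac{h^+}{h^-}.$$
By (9), $h^+=2(h_3-\lambda^{-1}h_0)$ and $h^-=2(\lambda h_0-h_3)$. They solve the recurrence, with $h^\pm(z+3)=\lambda^{\pm1}h^\pm(z)$. Neither vanishes identically, since $h_3/h_0$ is meromorphic on $\mathbb C$ while $\lambda$ has branch points.

Equations (9) and (10) give
$$h^+h^-=-4A\mathcal W,\qquad\frac{\rho(z+1)}{\rho(z)}=\frac{\lambda+u_2}{\lambda^{-1}+u_2}.\tag{11}$$
In particular, the constant in Lemma 6 is nonzero.

We work in the strip $\mathcal S=\{0\le\operatorname{Re}z\le\frac12\}$. It contains two conjugate branch points, on the line $\operatorname{Re}z=\frac14$. Crossing either ray replaces $R$ by $-R$ and $\rho$ by $1/\rho$. Define $z_*\in(\frac14,\frac38)$ by $\cos\frac{4\pi z_*}3=1-c$.

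**Lemma 7.** *In $\mathcal S$, the function $\rho$ has a simple zero at $d$ and simple poles at $\frac12-d$ and $z_*$. It has no other zeros or poles. It equals $-1$ at both branch points, and has finite nonzero limits as $y\to\pm\infty$ on each side of the rays. With $v=4\pi y$,*
$$|\rho(iy)|=1,\qquad|\rho(\tfrac12+iy)|^2=\frac{(R+r)^2+8(\cosh\frac v3-c)^3}{(R-r)^2+8(\cosh\frac v3-c)^3}.\tag{12}$$

*Proof.* Since $h$ is odd and real, $\rho(-z)=1/\rho(z)$ and $\rho(\bar z)=\overline{\rho(z)}$. These symmetries, together with (11) at $z=-\frac12+iy$, give (12).

*The zeros of $\Pi$.* At $z=d-\frac12$ and $z=d+1$, the function $\mathcal W$ has a pole, so (10) forces $h_0h_1\ne0$. At these points $h^+=-2h_1\neq0$, while $h^-$ has a simple pole. So $\rho$ has a simple zero at both. By symmetry it has a simple pole at $\frac12-d$.

At $z=d$, both $\lambda^{-1}+u_2$ and $\lambda+u_2=8-u_0-u_1-\lambda^{-1}$ have simple poles. By (11), the simple zero at $d+1$ gives a simple zero at $d$.

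*Other points.* Elsewhere in $\mathcal S$ the functions $h^\pm$ are finite. By (11), they can vanish only where $A=0$. The only such point is the simple zero $z_*$.

At $z_*$ we have $u_1u_2=1$ and $h_3=-u_2h_0$, and the multipliers are $-u_1$ and $-u_2$. Also $\tau_2<\tau_1<0$ there, so $|u_2/u_1|=|\tau_2/\tau_1|^3>1$. Thus $\lambda=-u_2$ and $h^-=0$. Since $h^+h^-$ has a simple zero, $\rho$ has a simple pole.

At a branch point, $S=0$ and $h^+h^-\ne0$, so $\rho=-1$.

*Infinity.* Use the identity $(h_3-h_{-3})^2=S^2h_0^2+4A\mathcal W$. With Lemmas 5 and 6, it shows that $e^{-2\pi iz}h^\pm$ converge as $y\to+\infty$. By (11), the limits have nonzero product. The case $y\to-\infty$ follows by conjugation. ∎

### 4.4. The period relation

Put $\psi=4\pi z_*=3\arccos(1-c)$.

**Proposition 8.** *The number $I+2J(3\omega)-J(\psi)$ is an even integer multiple of $J(\pi)$.*

*Proof.* On the slit strip define
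$$P(z)=\int_0^z\frac{dw}{R(w)},\qquad a=P(\tfrac14),\qquad\Theta=\operatorname{Re}P-a.$$
The harmonic function $\Theta$ equals $-a$ on the left side of $\mathcal S$ and $a$ on the right side. It vanishes on the segment $\sigma$ joining the two branch points. Hence both $\Theta$ and $\log|\rho|$ change sign when continued across a ray.

Apply Green's formula to these two functions. The two sides of each ray cancel. The horizontal contributions at infinity vanish by Lemma 7. We obtain
$$\int_{-\infty}^\infty\log|\rho(\tfrac12+iy)|\,\frac{dy}{R}+2\pi aN=-2\pi\big[\Theta(d)-\Theta(\tfrac12-d)-\Theta(z_*)\big].\tag{13}$$
By the Cauchy–Riemann equations, $N$ is the winding number along $\partial\mathcal S$ of the function $\hat\rho$ that equals $\rho$ for $\operatorname{Re}z<\frac14$ and $1/\rho$ for $\operatorname{Re}z>\frac14$.

The function $\hat\rho$ is analytic off $\sigma$ and has exactly three zeros. Its boundary values on the two sides of $\sigma$ are reciprocal, and equal $-1$ at both ends. Its winding number around $\sigma$ is therefore even, so $N$ is odd.

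Since $\Theta(\frac12-d)=-\Theta(d)$, the right side of (13) is $2\pi[a-2P(d)+P(z_*)]$. For real $x$ we have $4\pi P(x)=J(4\pi x)$. Substituting (12) gives
$$I+2J(3\omega)-J(\psi)=(1-N)J(\pi).\qquad∎$$

## 5. The multiple is zero, and the root is unique

Now let $\omega$ vary in $(0,\pi/3)$, with primes denoting derivatives in $\omega$. Put
$$\tilde I=\sqrt D\,I,\qquad\tilde J=\sqrt D\,J,\qquad\mathcal E=\tilde I+2\tilde J(3\omega)-\tilde J(\psi).$$
The parameter $D=\frac{33}2c-4c^3$ decreases from $12.5$ to $7.75$, and $\psi$ decreases from $3\pi/2$ to $\pi$. Also $3.82<\psi(\pi/4)<3.83$.

**Step 1: $\tilde I$ is decreasing.** Put $x=\cosh(v/3)$ and
$$w=\frac rR,\qquad\lambda=\frac{1+w}{1-w},\qquad u=\frac{8(x-c)^3}{\cosh v-\cos3\omega}.$$
The logarithm in $I$ is $\Lambda=\log\frac{\lambda+u}{\lambda^{-1}+u}$, and $0<\Lambda<2\log\lambda$. Let
$$b_1=\frac{3\sin3\omega}{\cosh v-\cos3\omega},\qquad b_2=\frac{3\sin\omega}{x-c}.$$
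Then
$$\frac{b_1}{b_2}=\frac{4c^2-1}{4(x^2+cx+c^2)-3}\le\frac13.$$
Differentiation gives
$$-\Lambda'=k_1w(b_1+\tan\omega)+k_2(b_2-b_1),$$
where
$$k_1=\frac\lambda{\lambda+u}+\frac1{1+\lambda u},\qquad k_2=\frac{\lambda u}{1+\lambda u}-\frac u{\lambda+u}.$$
Since $0\le k_2\le1$ and $0\le k_1\le2-k_2$,
$$0\le-\Lambda'\le b_2+2w\tan\omega.\tag{14}$$
The weight $\sqrt D/R$ also decreases, so $\tilde I$ decreases.

**Step 2: two bounds on $\tilde I$.** Put $l=\frac12\log\lambda$, so that $w=\tanh l$ and $\sinh l=r/\sqrt{\cosh v-\cos3\omega}$. Then
$$\tilde I\le\frac{\sqrt D}{\pi r}\int_0^\infty2l\tanh l\,dv.$$

At $\omega=0$, put $k^2=27/4$. The last integral equals
$$4\int_0^\infty\frac{kl\,dl}{\sqrt{k^2+\sinh^2l}}\le4\int_0^\infty l\min(1,2ke^{-l})\,dl<16.1.$$

At $\omega=\pi/4$, use $\cosh v-\cos3\omega\ge\max(1.7,e^v/2)$, which implies $l<1.6$. Splitting at $v=\log3.4$ bounds the integral by $3.2\log3.4+2(1.6)^2<9.05$.

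By Step 1,
$$\tilde I<5\ \text{ for all }\omega,\qquad\tilde I<3\ \text{ for }\omega\ge\pi/4.\tag{15}$$

**Step 3: $|\mathcal E|<2\tilde J(\pi)$.** Clearly $\mathcal E>-\tilde J(\psi)>-2\tilde J(\pi)$. Jensen's inequality gives $\tilde J(\pi)\ge\pi$. The function $J$ is convex on $[0,\pi]$ and satisfies $J(2\pi-t)=2J(\pi)-J(t)$. Hence
$$\frac{\mathcal E}{\tilde J(\pi)}\le\frac{\tilde I+6\omega-\psi}{\pi}.$$
By (15), the numerator is less than $5+\frac{3\pi}2-3.82$ for $\omega\le\pi/4$, and less than $3+\pi$ otherwise. Both numbers are less than $2\pi$.

Proposition 8 now shows that the value of $\omega$ determined by $\xi_3$ satisfies $\mathcal E=0$. This is equation (1).

**Step 4: $\mathcal E$ has at most one zero.** For $\omega\ge\pi/4$,
$$\frac{2J(3\omega)}{J(\psi)}\ge\frac{6\omega}\psi\sqrt{\frac{D-1}{D+1}}\ge1.23\sqrt{\frac{6.75}{8.75}}>1,$$
so $\mathcal E>0$ there.

For $\omega\le\pi/4$ we have $D\ge10.25$ and $|D'|\le10.5\sin\omega$. We also have
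$$\int_0^\infty b_2\,dv=9(\pi-\omega),\qquad\int_0^\infty\frac{r\sqrt D}{R^2}\,dv=\frac{r\sqrt D\operatorname{arcosh}D}{\sqrt{D^2-1}}<3.5.$$
By (14) and (15),
$$-\tilde I'\le\frac{9(\pi-\omega)}{2\pi}+\frac{3.5}\pi\tan\omega+\frac{5|D'|}{2D}\le4.5+2.8\sin\omega.$$

In the derivative of $2\tilde J(3\omega)-\tilde J(\psi)$, the moving endpoints contribute at least $5.7+3\sin\omega$. For the dependence on $D$, note that $|(1/D)'|\le0.1\sin\omega$. The derivative of $(1+\cos t/D)^{-1/2}$ in $1/D$ is at most $0.6|\cos t|$ in absolute value. So this dependence contributes at most $0.42\sin\omega$ in absolute value. Altogether,
$$\mathcal E'\ge1.2-0.22\sin\omega>0\qquad(0<\omega\le\pi/4).$$
Thus (1) has exactly one solution, and the theorem is proved. ∎
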